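\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Fl}{\mathbb F_\ell}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}

\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
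\def\numequation{\addtocounter{subsubsection}{1}\begin{equation}}
\renewcommand{\theequation}{\thesubsubsection}

\title[Homology growth in congruence towers]{Mod $\ell$ cohomology of covers with inseparable reduction, and the growth of homology in congruence towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Singer conjecture over every field, and with it L\"uck approximation in every characteristic along cofinal towers, for smooth projective varieties carrying a smooth projective family with immersive period map. The estimates save a power of the level and are uniform in the field. For the proof, we show that the reduction modulo $p$ of a deep congruence cover factors through a high power of Frobenius, and that this forces the mod $\ell$ cohomology of the cover to be small outside the middle degree.
\end{abstract}

\maketitle

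This paper determines the asymptotic growth of homology, with coefficients in an arbitrary field, in deep congruence covers of varieties that admit an immersive period map.

Let $S$ be a smooth quasi-projective complex variety and $f:\mathcal A\to S$ a smooth projective morphism. Suppose that, for some $m$, the period map of $\mathbb V=R^mf_*\Z/\mathrm{torsion}$ is an immersion. Let $X$ be a connected smooth projective variety of dimension $d$ with a morphism $X\to S$ which is \emph{semismall}, meaning that $\dim X\times_SX\le d$. Finite morphisms are semismall, and the case to keep in mind is $X=S$. We say that a finite unramified cover $Y\to X$ has \emph{level $N$} if $\mathbb V/N$ becomes constant on $Y$.

\begin{ithm}\label{A}
For each prime $p$ there are constants $C,\epsilon>0$ with the following property. If $Y\to X$ is a connected finite cover of level $p^n$ and $\F$ is a field of characteristic different from $p$, then for all $i$
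\[
\dim H^i(Y,\F)\le C\deg(Y/X)\,p^{-\epsilon n|i-d|}.
\]
\end{ithm}

The cover need not be Galois, nor a congruence cover; it only has to dominate one. Using two primes, we reach every field.

\begin{ithm}\label{B}
Let $(Y_m)$ be a sequence of connected finite covers of $X$ such that, for each $n$, all but finitely many $Y_m$ have level $6^n$. Then, uniformly over all fields~$\F$,
\[
\lim_{m\to\infty}\frac{\dim H^i(Y_m,\F)}{\deg(Y_m/X)}=
\begin{cases}0&\text{if } i\ne d,\\ (-1)^d\chi(X)&\text{if } i=d.\end{cases}
\]
The torsion subgroup of $H^\bullet(Y_m,\Z)$ is generated by $o(\deg(Y_m/X))$ elements.
\end{ithm}

(Both theorems are proved in Subsection~\ref{subsec:complex}.) The hypothesis on $(Y_m)$ holds for every cofinal tower. For $X$ one can take any smooth projective variety finite over a subvariety of a Siegel modular variety of neat level, or the base of any complete family of polarised Calabi--Yau manifolds with injective Kodaira--Spencer map. The proof also covers compact Shimura varieties of all types (Remark~\ref{rem:Shimura}). We do not bound the order of the torsion, and Theorem~\ref{A} says nothing about $\F_p$-coefficients when the level is a power of $p$.

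\smallskip
{\bf Relationship with the conjectures of Singer and L\"uck.}
Along a descending chain of normal finite index subgroups with trivial intersection, the normalised rational Betti numbers converge to the $L^2$-Betti numbers \cite{Lu1}. Singer's conjecture predicts that for a closed aspherical manifold these vanish outside the middle degree, and Gromov \cite{Gr} proved this vanishing for K\"ahler hyperbolic manifolds. With $\Fl$-coefficients there is no such analytic method, and even the existence of the limit is a problem. For aspherical spaces it was conjectured that the limit exists and is independent of the field; see \cite{BLLS,Lu2}. Avramidi, Okun and Schreve \cite{AOS1,AOS2} showed that this, and the $\Fl$-version of Singer's conjecture, fail for some closed aspherical manifolds. The remaining problem is to decide these statements in the classes where the rational statement is known by analysis. Theorem~\ref{B} does so for the class coming from families of algebraic varieties: in the language of \cite{AOS2}, the upper and lower homology growths of $X$ agree, do not depend on the field, and are concentrated in the middle degree.

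\smallskip
{\bf Inseparable reduction.}
Although the statements are topological, the proof is $p$-adic. Call a morphism $Y\to\PP^N_{\Qpbar}$ \emph{$q$-inseparable}, for $q$ a power of $p$, if the ratios of the coordinates have approximate $q$th roots on $Y$ (Definition~\ref{def:insep}). In Section~\ref{sec:insep} we prove the following.

\begin{ithm}\label{C}
Let $X$ be a connected smooth projective variety of dimension $d$ over $\Qpbar$, and let $x:X\to\PP^N$ be semismall. There is a constant $C$ such that, for every connected finite \'etale cover $Y\to X$ on which $x$ is $q$-inseparable, and every $\ell\ne p$,
\[
\dim H^i(Y,\Fl)\le C\deg(Y/X)\,q^{-|i-d|}.
\]
\end{ithm}

In Section~\ref{sec:roots} we construct the approximate roots in towers whose $p$-adic Higgs field is injective. Section~\ref{sec:covers} combines the two results, and an appendix collects the facts that we use about general hyperplane sections.

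\smallskip
{\bf Remark on related papers.}
For Shimura varieties, $\F_p$-cohomology in the $p$-power tower is controlled by the vanishing theorems of Scholze \cite{Sc3}, Hansen--Johansson \cite{HJ} and He \cite{He}. These rest on the comparison with the cohomology of $\cO^+/p$, so they are tied to $\ell=p$. For $\ell\neq p$, Caraiani--Scholze \cite{CS} and later authors treat the generic part of the cohomology of Shimura varieties, using Hecke operators, which a general $X$ lacks. For other results on homology growth see \cite{ABFG} and, for real hyperbolic manifolds, \cite{FS}. Closest in form to Theorem~\ref{C} are the estimates of \cite[4.5.1]{BBD} and \cite{RS} for products of curves and abelian varieties. There the polarisation becomes divisible along the tower, which we cannot assume.

Section~\ref{sec:roots} is related to a conjecture of Rodr\'iguez Camargo \cite{RC} on the perfectoidness of such towers, and to He's stalkwise theorem \cite{He}. We need functions at finite level on a fixed affinoid, together with a rate, so we argue directly. Subsection~\ref{subsec:models} adapts the global generation argument of Hacon--Lamarche--Schwede \cite{HLS}.

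\smallskip
{\bf Conventions.}
We write $k=\overline{\F}_p$, and $F$ denotes a finite extension of $\Q_p$ with uniformiser $\varpi$. Valuations are normalised by $v(p)=1$, and on an affinoid algebra $v$ is the spectral valuation. Analytic spaces are adic spaces over $\Cp$. We fix compatible roots of unity and omit Tate twists. The prime $\ell$ is different from $p$, and perverse sheaves have $\Fl$-coefficients. For a complex $\cG$ on a closed subscheme $Z$ of a projective space, $\chi_a(\cG)$ and $b_a(\cG)$ are the Euler characteristic and the total dimension of $H^\bullet(Z\cap\Lambda_a,\cG)$, where $\Lambda_a$ is a general linear subspace of codimension $a\geq0$. We put $b(\cG)=\max_a b_a(\cG)$. We assume $d\ge1$.

\section{Cohomology of covers with inseparable reduction}\label{sec:insep}

\subsection{Introduction}
If $x^*\cO(1)$ were the $q$th power of a very ample line bundle on $Y$, then Theorem~\ref{C} would follow from the weak Lefschetz theorem and a Chern class computation. In our situation the root exists only on the special fibre of a model, whose singularities we do not control. We therefore replace $Y$ by its nearby cycles. We first embed a suitable model by a line bundle that does not depend on $q$. This bounds the cohomology of linear sections of the nearby cycles. We then degenerate a hyperplane into $q$ divisors of small degree, and use Beilinson's basic lemma to see that their contributions cannot cancel.

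\begin{defn}\label{def:insep}
Let $Y$ be smooth and projective over $\Qpbar$, and let $x=[x_0:\dots:x_N]$ be a morphism $Y\to\PP^N$. Let $U_i\subset Y^\an$ be the locus where $|x_l|\le|x_i|$ for all $l$. We say that $x$ is \emph{$q$-inseparable} if for all $i,l$ there is $s\in\cO(U_i)$ with $v(s^q-x_l/x_i)>0$.
\end{defn}

This property passes to finite covers of $Y$. Let $\Phi_q:\PP^N_k\to\PP^N_k$ be the map raising the coordinates to the $q$th power.

\begin{lem}\label{lem:frob}
Suppose that $x$ is $q$-inseparable, and that $F$ is a sufficiently large field of definition. If $\cY$ is a normal flat projective model of $Y$ over $\cO_F$ to which $x$ extends, then $x:(\cY_k)_{\mathrm{red}}\to\PP^N_k$ factors through $\Phi_q$.
\end{lem}

\begin{proof}
Let $B$ be the integral closure of $\cO_F[x_0/x_i,\dots,x_N/x_i]$ in $\cO(Y_{x_i\ne0})$. By Stein factorisation and GAGA, $B\otimes\Qpbar$ is dense in $\cO(U_i)$, so after enlarging $F$ we may take $s\in B[1/p]$. Some power of $s^q-x_l/x_i$ lies in $p\widehat B\cap B[1/p]=pB$. Hence $s\in B$, so $s$ is regular on $\cY_{x_i\neq0}$, and it is a $q$th root of $x_l/x_i$ on the reduced special fibre. Such roots are unique, so they glue to the required morphism.
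\end{proof}

\subsection{Models of bounded degree}\label{subsec:models}
We use the following case of a theorem of Bhatt \cite[Thm.~1.2]{Bh}.

\begin{thm}\label{thm:Bhatt}
Let $\cY$ be an integral proper flat $\cO_F$-scheme of relative dimension $d$, with an ample line bundle $L$. There is a finite surjective morphism $\cY'\to\cY$, pullback along which kills $H^i(\cY_{p=0},L^{-j})$ for all $i<d$ and $j>0$.
\end{thm}

Let $X\subset\PP^{N'}_F$ be smooth and projective of dimension $d$, and put $L=\cO(1)$. Let $Y\to X$ be finite \'etale with $Y$ geometrically connected, and let $\cY$ be the normalisation of $\PP^{N'}_{\cO_F}$ in $Y$. After enlarging $F$, we assume that there are linear forms $z_0,\dots,z_d$ over $\cO_F$ with no common zero on $\cY$.

\begin{prop}\label{prop:model}
There are a flat closed subscheme $\cZ\subset\PP^M_{\cO_F}$, for some $M$, and a morphism $\cZ\to\cY$ which is an isomorphism on generic fibres, such that $\cO_\cZ(1)\otimes L^{-1}$ is globally generated and restricts to $\omega_Y\otimes L^{d+1}$ on $Y$.
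\end{prop}

\begin{proof}
Let $\cY^+$ be the normalisation of $\cY$ in an algebraic closure of $F(Y)$, and put $P_j=H^d(\cY^+,L^{-j})$ for $j>0$. Theorem~\ref{thm:Bhatt}, applied to all finite covers of $\cY$, shows that $L^{-j}/\varpi$ has cohomology on $\cY^+$ only in degree $d$. Thus $P_j$ is torsion-free and $P_j/\varpi=H^d(\cY^+,L^{-j}/\varpi)$. Let $W_j$ be the image of
\[
\Hom_{\cO_F}(P_j,\cO_F)\to \Hom_{\cO_F}\bigl(H^d(\cY,L^{-j}),\cO_F\bigr)\subset H^0(Y,\omega_Y\otimes L^j).
\]
Each $W_j$ is finitely generated over $\cO_F$, and $\bigoplus_j W_j$ is a module over the section ring of $(\cY,L)$. We claim that
\numequation\label{eq:gen}
W_{j+1}=z_0W_j+\dots+z_dW_j\qquad(j\ge d+1).
\end{equation}
Indeed, for such $j$ all terms of the Koszul complex
\numequation\label{eq:Koszul}
0\to L^{-j-1}\to (L^{-j})^{d+1}\to\dots\to L^{-j+d}\to0
\end{equation}
are negative, so $P_{j+1}\to P_j^{d+1}$ is injective modulo $\varpi$. Extend a basis of $P_{j+1}/\varpi$ to one of $P_j^{d+1}/\varpi$. Lifts of these are bases modulo every power of $\varpi$, so every functional on $P_{j+1}$ extends to $P_j^{d+1}$. This is \eqref{eq:gen}.

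Next we show that $W_{d+1}$ has no base point on $Y$. Let $y\in Y$ be a closed point. The linear projections $\nu:\cY\to\PP^d_{\cO_F}$ form a non-empty $p$-adically open family, so by Bertini's theorem on $X$ we can choose one which is \'etale over $\nu(y)$. For the corresponding linear forms and $j=d$, the iterated boundary map $H^0(\cY^+,\cO/\varpi)\to P_{d+1}/\varpi$ of \eqref{eq:Koszul} is injective, by the same vanishing. So some functional $\lambda$ on $P_{d+1}$ is non-zero on the generator of $H^d(\PP^d,\cO(-d-1))$.

Let $\widetilde Y$ be the normalised Galois closure of $Y\to\PP^d_F$, and define $\widetilde W_j$ as above, using the dualising sheaf of $\widetilde Y$. The trace carries $\widetilde W_j$ into $W_j$. The section in $\widetilde W_{d+1}$ defined by $\lambda$ has nowhere vanishing trace on $\PP^d_F$, so it is non-zero at some geometric point over $\nu(y)$. The Galois group preserves $\widetilde W_{d+1}$ and permutes these points transitively, so none of them is a base point. Multiplying by sections of powers of $L$, we see that for large $j$ the space $\widetilde W_j[1/p]$ surjects onto the sections of $\omega_{\widetilde Y}\otimes L^j$ on the fibre over $\nu(y)$. Taking traces, $y$ is not a base point of $W_j$. By \eqref{eq:gen} it is not a base point of $W_{d+1}$.

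Let $(w_\alpha)$ be a basis of $W_{d+1}$. Let $\cZ$ be the closure of the image of $Y$ in $\PP(W_{d+1})\times\PP^{N'}_{\cO_F}$, with the Segre embedding. It remains to see that $\cZ\to\PP^{N'}$ factors through $\cY$. Let $z$ be a coordinate on $\PP^{N'}$ and let $s\in\cO(\cY_{z\ne0})$. For large $e$ we have $z^es\,w_\beta\in W_{d+1+e}$. By \eqref{eq:gen}, $s=\sum_\alpha (Q_\alpha/z^e)(w_\alpha/w_\beta)$ for certain forms $Q_\alpha$ of degree $e$ over $\cO_F$. So $s$ is regular on the chart $zw_\beta\ne0$ of $\cZ$, as required.
\end{proof}

\subsection{Nearby cycles}
Let $\cZ\subset\PP^M_{\cO_F}$ be any flat model of $Y$, and let $\cF=R\Psi(\Fl[d])$ be the complex of nearby cycles on $\cZ_k$. Recall that $R\Psi$ preserves perversity, and commutes with proper direct image and smooth pullback \cite[\S4]{Il}.

\begin{lem}\label{lem:nearby}
For all $a$ we have $b_a(\cF)\le b_a(\Fl[d])$, the latter being computed on $Y_{\Qpbar}\subset\PP^M$.
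\end{lem}

\begin{proof}
Let $B$ be the Grassmannian over $\cO_F$ of subspaces of codimension $a$. The universal linear section is smooth over $\cZ$ and proper over $B$. Let $K$ be the direct image of $\Fl[d]$ from it to $B_{\Qpbar}$. Then $R\Gamma(\cZ_k\cap\Lambda_a,\cF)$ is the stalk of $R\Psi K$ at a geometric generic point $\beta$ of $B_k$.

The strict henselisation $A$ of $B$ at $\beta$ is a discrete valuation ring with uniformiser $\varpi$. The stalk is the Galois cohomology of the compositum $\mathrm{Frac}(A)\cdot\Qpbar$ with coefficients in the geometric generic stalk $K_{\bar\eta}$. This field contains all roots of $\varpi$, so its absolute Galois group $P$ is pro-$p$. Hence $H^i(R\Psi K)_\beta=H^i(K_{\bar\eta})^P$, which proves the inequality.
\end{proof}

\subsection{An estimate in characteristic $p$}
Let $Z\subset\PP^M_k$ be a closed subscheme of dimension at most $d$. For $h\in H^0(Z,\cO(1))$, let $Z_h$ be the affine open set $h\ne0$. In the next lemma $h$ need not be the restriction of a linear form.

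\begin{lem}\label{lem:semicont}
If $\cG$ is perverse on $Z$ and $a$ is a general linear form, then for every $h\in H^0(Z,\cO(1))$ we have $\dim H^0_c(Z_h,\cG)\le\dim H^0_c(Z_a,\cG)$.
\end{lem}

\begin{proof}
Put $h_t=(1-t)a+th$. The projection $\pi:\{h_t\ne0\}\to\mathbb A^1$ is affine, so by Artin vanishing $R\pi_!\cG[1]$ lies in perverse degrees $\ge0$. Thus $R^0\pi_!\cG$ has no sections with finite support, and its stalk at $t=1$ has dimension at most its generic rank. (This is the degeneration argument of \cite[\S3]{WZ}.)

To see that the generic rank is attained at $t=0$, it suffices to show that the proper map $\{h_t=0\}\to\mathbb A^1$ is locally acyclic for $\cG$ along $t=0$. By \cite[Thm.~1.3]{Be2}, the singular support $SS(\cG)\subset T^*\PP^M$ has dimension $M$. Its projectivisation therefore does not dominate the dual projective space, so no non-zero conormal vector of $H=\{a=0\}$ lies in $SS(\cG)$. Locally, extend $h$ to an open set $U\subset\PP^M$. Then $Q=\{h_t=0\}\subset U\times\mathbb A^1$ is smooth over $\mathbb A^1$ near $t=0$. Suppose that at a point with $t=0$ some $\xi\in SS(\cG)$ pulls back to $c\,dt$ on $Q$. Then $\xi|_H=0$, so $\xi=0$ and $c=0$. Thus the pair $U\leftarrow Q\to\mathbb A^1$ is $SS(\cG)$-transversal near $t=0$, and local acyclicity is the defining property of the singular support.
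\end{proof}

\begin{prop}\label{prop:charp}
Let $s:Z\to\PP^N_k$ be a morphism and $q\geq1$ an integer such that $\cO_Z(1)\otimes s^*\cO(-q)$ is globally generated. If $\cF$ and $Rs_*\cF$ are both perverse, then
\[
\dim H^i(Z,\cF)\le C_d\,b(\cF)\,q^{-|i|},
\]
where $C_d$ depends only on $d$.
\end{prop}

\begin{proof}
The cohomology vanishes for $|i|>d$, so we may assume $q\ge d$ and $i\ne0$. For a perverse sheaf $\cG$ on $Z$, put $\nu(\cG)=\chi_0(\cG)-2\chi_1(\cG)+\chi_2(\cG)$. This is non-negative by Lemma~\ref{lem:basic}.

Let $D_1,\dots,D_q$ be the preimages under $s$ of general hyperplanes, and let $D_0$ be a general member of $|\cO_Z(1)\otimes s^*\cO(-q)|$. Their sum is the divisor of some $h\in H^0(Z,\cO(1))$. Write $D_J=\bigcap_{l\in J}D_l$, and let $\cG_h$ be the extension by zero of $\cG|_{Z_h}$, which is perverse. By inclusion and exclusion,
\[
\nu(\cG_h)=\sum_{J\subset\{0,\dots,q\}}\nu\bigl(\cG|_{D_J}[-|J|]\bigr).
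\]
Every complex on the right is perverse, so every term is non-negative. On the other hand, in the notation of Lemma~\ref{lem:basic}, that lemma and Lemma~\ref{lem:semicont} give
\[
\nu(\cG_h)=\dim H^0_c(Z_h,\cG^\dagger)\le\dim H^0_c(Z_a,\cG^\dagger)\le 8\,b(\cG).
\]
For the last step, note that $R\Gamma_c(Z_a,\cG^\dagger)$ is built by triangles from the cohomology of $\cG$ on the eight intersections of subsets of three general hyperplanes. The $\binom qj$ subsets $J\subset\{1,\dots,q\}$ of size $j$ all contribute the same number. So for such $J$,
\[
|\nu(\cG|_{D_J})|\le 8\,b(\cG)\Big/\binom qj .
\]
Apply this to $\cG=\cF|_{\Lambda_a}[-a]$ for $0\le a\le d$, and use the identity $\chi_0=\sum_a(a+1)(\chi_a-2\chi_{a+1}+\chi_{a+2})$. For $1\le j\le d$ we obtain
\[
|\chi_j(Rs_*\cF)|=|\chi(D_J,\cF)|\le4(d+1)(d+2)\,(d/q)^{j}\,b(\cF).
\]
For $j>d$ the left side is zero. Now apply Lemma~\ref{lem:Katz} to $Rs_*\cF$.
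\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Fix a projective embedding $x'$ of $X$, and embed $X$ in $\PP^{N'}$ by the Segre product of $x$ and $x'$. Thus $L=x^*\cO(1)\otimes x'^*\cO(1)$. Given $Y$, choose $F$ large, and let $\cZ\to\cY$ be as in Proposition~\ref{prop:model}. Put $Z=(\cZ_k)_{\mathrm{red}}$ and $\cF=R\Psi(\Fl[d])$, so that $H^i(Y,\Fl)=H^{i-d}(Z,\cF)$.

By Lemma~\ref{lem:frob} we have $x=\Phi_q\circ s$ on $Z$ for some morphism $s$, and $\cO_Z(1)\otimes s^*\cO(-q)$ is globally generated. Since $x$ is semismall on $Y$, the complex $Rx_*\cF=R\Psi(Rx_*\Fl[d])$ is perverse. As $\Phi_q$ is a universal homeomorphism, $Rs_*\cF$ is perverse too.

Let $\eta=c_1(\omega_X\otimes L^{d+2})$. Since $Y\to X$ is \'etale, the general linear section $Y\cap\Lambda_a$ has Euler characteristic
\[
\deg(Y/X)\int_X c(T_X)\Bigl(\frac{\eta}{1+\eta}\Bigr)^a .
\]
By Lemmas~\ref{lem:Katz} and~\ref{lem:nearby}, $b(\cF)\le C'\deg(Y/X)$, with $C'$ depending only on $(X,L)$. The theorem follows from Proposition~\ref{prop:charp}. \qed

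\section{Approximate roots in $p$-adic towers}\label{sec:roots}

The goal of this section is Theorem~\ref{thm:roots}. Here $d$ denotes the dimension of the base of the tower.

\subsection{Preliminaries}
Call a valued field $E$ \emph{divisorial} if it is a finite extension of the completion of $\Cp(t_1,\dots,t_d)$ for the Gauss norm. It has the same value group as $\Cp$. By the stability theorem of Grauert and Remmert \cite[5.3.2]{BGR}, we can choose the units $t_i$ so that the extension is unramified; we then call them \emph{coordinates}. The completed module of differentials $\Omega_E^+$ of $\cO_E$ over $\cO_{\Cp}$ is free on the $\dlog t_i$. We write $v_E$ for the valuation on $\Omega^i_E=\bigwedge^i\Omega_E^+[1/p]$ with unit ball $\bigwedge^i\Omega_E^+$.

Let $\cC$ be a completed algebraic closure of $E$, and $G_E$ the absolute Galois group. For $u\in E^\times$, let $\kappa(u):G_E\to\Z_p$ be the Kummer character. By Faltings and Hyodo (\cite{Fa,Hy}; see also \cite[Lem.~5.5, 5.6]{Sc1} and \cite[Lem.~3.24]{Sc2}), there is an isomorphism of graded $E$-algebras
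\[
\Omega_E^\bullet\cong H^\bullet(G_E,\cC),\qquad \dlog u\mapsto\kappa(u).
\]
Moreover $H^i(G_E,\cO_\cC)$ is almost isomorphic to the direct sum of $\bigwedge^i\Omega_E^+$ and a module killed by $\zeta_p-1$. For a continuous cochain $\psi$, let $v(\psi)$ be the least valuation of its values. We use three consequences.
\begin{enumerate}
\item[(a)] The class of a cocycle $\psi$ satisfies $v_E([\psi])\ge v(\psi)$, and every class has a representative for which equality holds.
\item[(b)] If $z\in\cC$ and $v(\partial z)\ge M$, then $v(z-z')\ge M-2$ for some $z'\in E$.
\item[(c)] If $E'/E$ is finite, $y\in E'$ and $\omega\in\Omega_E^d$, then $v_E(\tr(y)\,\omega)\ge v(y)+v_{E'}(\omega)$.
\end{enumerate}
Here (c) follows from (a) by corestriction.

\begin{lem}\label{lem:Cartier}
If $x\in\cO_E$ and $v_E(dx)\ge e$, for an integer $e\geq1$, then $x$ is a $p^e$th power modulo $p$.
\end{lem}

\begin{proof}
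We have $\cO_E/p^e\cong\cO_{\Cp}\otimes_{W(k)}A/p^e$, where $A$ is a local ring of a smooth $W(k)$-scheme. On $A/p^e$ the kernel of $d$ consists of the sums $\sum_ip^iy_i^{p^{e-i}}$, by the Cartier isomorphism \cite[III.1.4]{IR}. Kernels commute with flat base change. So modulo $p$ the element $x$ is an $\cO_{\Cp}$-linear combination of $p^e$th powers, and hence is itself a $p^e$th power.
\end{proof}

\begin{lem}\label{lem:upper}
If $E'/E$ is finite abelian of exponent dividing $p^e$, then $v_{E'}(\omega)\le v_E(\omega)+d(e+2)$ for all $\omega\in\Omega_E^d$.
\end{lem}

\begin{proof}
The substitution $t_i\mapsto t_i+p^{e+2}h_i$ extends to a homomorphism $\tau:\cO_E\to\cO_E\langle h_1,\dots,h_d\rangle$ congruent to the inclusion modulo $p^{e+2}$. For a unit $u$, the quotient $\tau(u)/u$ has a $p^e$th root with constant term $1$. By Kummer theory $\tau$ extends to $E'\to E'\langle h\rangle$, and by integrality it carries $\cO_{E'}$ into $\cO_{E'}\langle h\rangle$. So $p^{e+2}\partial/\partial t_i$ preserves $\cO_{E'}$. The Jacobian of coordinates of $E'$ with respect to the $t_i$ therefore has valuation at least $-d(e+2)$.
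\end{proof}

\begin{lem}\label{lem:Kummer}
Let $u_1,\dots,u_d\in\cO_E^\times$, and suppose that $\delta=v_E(\bigwedge_i\dlog u_i)$ is finite. Put $E'=E(u_1^{1/p},\dots,u_d^{1/p})$ and $\delta'=v_{E'}(\bigwedge_i\dlog u_i^{1/p})$. Then
\[
0\le\delta'\le\delta-\tfrac1p\min(\delta/d,1).
\]
\end{lem}

\begin{proof}
By (c), $\delta'\le\delta-d+v(\tr y)-v(y)$ for every non-zero $y\in E'$. If $[E':E]<p^d$, then $y=1$ gives $\delta'\le\delta-1$. So assume that $[E':E]=p^d$.

The $p$th powers form a subring $P$ of $\cO_E/p$, which is a quotient of a valuation ring, and $\cO_E/p$ is free over $P$ of rank $p^d$. Let $N$ be the $P$-span of the monomials $u^a$ with $0\le a_i<p$. Let $e\in[0,1]$ be the valuation of the largest elementary divisor of the square matrix expressing these monomials in a basis; we set $e=1$ if that divisor is zero. If $e<1$, then $p^et_i\in N$. So $p^e\Omega_E^+\subset\sum_i\cO_E\,du_i+p\,\Omega_E^+$, whence $\delta\le de$. Thus $e\ge\min(\delta/d,1)$ in all cases.

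By the definition of $e$, there are $f_a\in\cO_E$, one of them a unit, with $v(\sum f_a^pu^a)\ge e$. Then $y_0=\sum f_au^{a/p}$ has $v(y_0)\ge e/p$. If $f_a$ is a unit, then $y=y_0u^{-a/p}$ has trace $p^df_a$, and so $\delta'\le\delta-e/p$.
\end{proof}

\subsection{The Higgs field}\label{subsec:Higgs}
Let $S$ be a smooth variety of dimension $d$ over $F$, and let $\mathbb L$ be an \'etale local system of free $\Z_p$-modules of rank $r$ on $S$. Let $S_n\to S$ be the torsor of trivialisations of $\mathbb L/p^n$, and put $K_n=1+p^nM_r(\Z_p)$.

Liu and Zhu \cite[Thm.~2.1]{LZ} attach to $\mathbb L$ a rank $r$ vector bundle $\mathcal H$ on $S^\an$ with a nilpotent Higgs field $\theta$, and an isomorphism $\mathcal H\otimes\cO\mathbb C\cong\mathbb L\otimes\cO\mathbb C$ compatible with Higgs fields. We assume that \emph{the Higgs field is injective}: the map $T_S\to\mathrm{End}(\mathcal H)$ is injective on every fibre.

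Consider an affinoid $V^0\subset S^\an$ on which $\mathcal H$ is free, and which has a toric chart $(T_1,\dots,T_d)$, that is, a map to the torus composed of rational embeddings and finite \'etale maps. Write $\theta=\sum_i\theta_i\dlog T_i$. Let $n_0\ge1$, and let $V$ be a rational subset of the preimage of $V^0$ in $S_{n_0}^\an$. Let $V_n\subset S_n^\an$ be the preimage of $V$, and put $R=\cO(V)$ and $R_n=\cO(V_n)$. For an $R$-algebra $A$, put $A^{(m)}=A[T_1^{1/p^m},\dots,T_d^{1/p^m}]$. The completion of $\bigcup_mR^{(m)}$ is perfectoid \cite[Lem.~4.5]{Sc1}. The group $K_{n_0}\times\Gamma$, where $\Gamma=\Z_p^d$, acts on the completion $\widetilde R$ of $\bigcup_{n,m} R_n^{(m)}$.

Over $\widetilde R$ the sheaf $\cO\mathbb C$ is a polynomial ring in $d$ variables, on which $\Gamma$ acts by translations and the Higgs field by the partial derivatives. Setting the variables equal to zero in the isomorphism above, we obtain, for a suitable sign convention, a matrix $\phi\in\GL_r(\widetilde R)$ with
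\numequation\label{eq:phi}
(g,\gamma)\phi=g^{-1}\phi\exp\Bigl(\sum_i\gamma_i\theta_i\Bigr)\qquad(g\in K_{n_0},\ \gamma\in\Gamma).
\end{equation}
The matrices $\Theta_i=\phi\theta_i\phi^{-1}$ are $\Gamma$-invariant, and they are linearly independent at every point.

\begin{defn}
We call $V$ \emph{good} if there are $d$ matrix positions, labelled $b=1,\dots,d$, such that $\Delta=\det(\Theta_i^b)_{i,b}$ is a unit of $\widetilde R$.
\end{defn}

Rational subsets and preimages of good affinoids are good. The non-vanishing of a minor is a $\Gamma$-invariant open condition, so every point of $\varprojlim|S_n^\an|$ lies over a good affinoid at some level.

Fix a good affinoid $V$. Below, $c$ denotes a constant independent of $n$, whose value may change. The completed residue field $E_{n_0}$ at any of the finitely many Shilov points of $V$ is divisorial, by Noether normalisation. By a \emph{generic point} we mean a continuous extension $\widetilde R\to\cC$ of such a map $R\to E_{n_0}$. It determines a Shilov point of each $V_n$, with field $E_n$, and a homomorphism $(\rho,\kappa):G_{E_{n_0}}\to K_{n_0}\times\Gamma$. Here $\kappa_i=\kappa(T_i)$ and $G_{E_n}=\rho^{-1}(K_n)$. Generic points over a given Shilov point are conjugate, and generic points compute the spectral valuation on $\widetilde R$.

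Let $a_b:K_n\to\Z/p^n$ be the homomorphism given by the entry $b$ of $(g-1)/p^n$. At a generic point, choose $u_b\in\cO_{E_n}^\times$ with $\kappa(u_b)\equiv a_b\circ\rho\pmod{p^n}$. Put
\[
\alpha=\textstyle\bigwedge_b\dlog u_b,\qquad\omega_T=\bigwedge_i\dlog T_i .
\]

\begin{prop}\label{prop:Sen}
For large $n$, the following hold at every generic point.
\begin{enumerate}
\item $v_{E_n}(\dlog T_i)\ge n-c$.
\item $v_{E_n}(\alpha)\le c\log n$, and $\alpha/\omega_T\in p^{-nd}\Delta\,(1+p\cO_\cC)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $E=E_n$, and let $m$ be the least of $n$ and the $v_E(\dlog T_i)$.

We first show that $m\to\infty$ with $n$. The $\theta_i$ are commuting, nilpotent and independent, so they exponentiate to a closed subgroup $U\cong\mathbb G_a^d$ of $\GL_r$ over $E_{n_0}$. The torsor $\GL_r\to\GL_r/U$ is trivial over affine open sets. Hence there is a $U$-equivariant rational map $\GL_r\dashrightarrow\mathbb G_a^d$ over $E_{n_0}$ which is regular at $\phi$. By \eqref{eq:phi}, its value $(z_i)$ at $\phi$ satisfies $\partial z_i=\kappa_i$ on $\ker\rho=\bigcap_n G_{E_n}$. By compactness, $\kappa_i-\partial z_i$ becomes uniformly small on $G_{E_n}$, and (a) gives the claim.

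By (a) and (b) we can write $\kappa_i=\kappa_i'+\partial z'_i$ on $G_E$, with $v(\kappa_i')\ge m$ and $v(z'_i)\ge-2$. The matrix $\phi'=\phi\exp(-\sum z'_i\theta_i)$ and its inverse are bounded independently of $n$, and
\[
\sigma\phi'=\rho(\sigma)^{-1}\phi'\exp\Bigl(\sum_i\kappa_i'(\sigma)\theta_i\Bigr)\qquad(\sigma\in G_E).
\]
Thus $v(\partial\phi')\ge m-c$. By (b), $\phi'=(1+\eta)\phi_E$ with $\phi_E\in\GL_r(E)$ and $v(\eta)\ge m-c$. Put $\Xi_i=\phi_E\theta_i\phi_E^{-1}\in M_r(E)$, so that $v(\Xi_i-\Theta_i)\ge m-c$. Expanding the displayed equation to first order gives
\[
v\Bigl(\partial\eta+(\rho-1)-\sum_i\kappa_i'\,\Xi_i\Bigr)\ge2m-c .
\]
The entry $b$ of $\rho-1$ is congruent to $p^n\kappa(u_b)$ modulo $p^{2n}$. So by (a),
\numequation\label{eq:Sen}
v_E\Bigl(p^n\dlog u_b-\sum_i\Xi_i^b\dlog T_i\Bigr)\ge2m-c .
\end{equation}
For large $n$ the matrix $(\Xi_i^b)$ has bounded inverse, because $V$ is good. Since $v_E(\dlog u_b)\geq0$, it follows that $m\ge\min(n,2m)-c$. As $m\to\infty$, this forces $m\ge n-c$, which is (1).

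For $n\le n'\le2n$ the extension $E_{n'}/E_n$ is abelian of exponent dividing $p^{n'-n}$. Applying Lemma~\ref{lem:upper} $O(\log n)$ times gives $v_E(\omega_T)\le nd+c\log n$. Dividing \eqref{eq:Sen} by $p^n$ and taking the exterior product gives
\[
v_E\bigl(\alpha-p^{-nd}\det(\Xi_i^b)\,\omega_T\bigr)\ge n-c .
\]
The subtracted term has valuation at most $c\log n$, and $v(\det(\Xi_i^b)-\Delta)\ge n-c$. This proves (2).
\end{proof}

\subsection{Construction of the roots}

\begin{thm}\label{thm:roots}
Let $V$ be good. There is $\epsilon>0$ such that, for all large $n$, all powers $q\le p^{\epsilon n}$ of $p$, and all $x\in R$ with $v(x)\ge0$, there is $s\in R_{2n}$ with $v(s^q-x)>0$.
\end{thm}

\begin{proof}
An approximate root exists in the toric tower. We project it to a level between $n$ and $2n$, using a ratio of Tate's normalised traces.

Put $j=\lfloor n/2\rfloor$ and $M=n-j$. Let $K'\subset K_n$ be the subgroup where all $a_b\equiv0\pmod{p^j}$, and let $R'=R_{2n}^{K'}$. At a generic point, the field attached to $R'$ is $E'=E_n(u_1',\dots,u_d')$, where $u_b'=u_b^{1/p^j}$. Put $\alpha'=\bigwedge_b\dlog u_b'=p^{-jd}\alpha$. Start from Proposition~\ref{prop:Sen}(2) and apply Lemma~\ref{lem:Kummer} $j$ times. After $O(\log n)$ steps the valuation is at most $d$, and each later step multiplies it by at most $1-1/pd$. So for some $\epsilon\in(0,\frac12)$ and all large $n$,
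\numequation\label{eq:small}
0\le v_{E'}(\alpha')\le\tfrac13p^{-\epsilon n}.
\end{equation}
Fix such an $n$, and a rational number $\mu>0$ with $2d\mu\le\frac13p^{-\epsilon n}$.

\emph{Step 1: a cocycle on $\Gamma$.} By almost purity \cite[Thm.~7.9]{Sc0}, for some $m$ there is $w\in R_{2n}^{(m)}$ with $v(w)\ge-\mu$ whose trace to $A:=R'^{(m)}$ is $1$. Enlarging $m$, we may assume that there is $y\in R^{(m)}$ with $v(y^q-x)\ge1$. Choose integer lifts $a_b'$ of the homomorphisms $a_b/p^j:K'/K_{2n}\to\Z/p^M$, and put
\[
h_b=\sum_{g\in K'/K_{2n}}a_b'(g)\,g(w),\qquad\psi_b(\gamma)=\tr\bigl(w\,(\gamma h_b-h_b)\bigr)\in A .
\]
We have $v(gh_b-h_b+a_b'(g))\ge M-\mu$. In particular $\gamma h_b-h_b$ is $K'$-invariant to this precision. Therefore $v(\psi_b)\ge-2\mu$ and, as cochains on $K'\times\Gamma$,
\numequation\label{eq:psi}
v(\psi_b-a_b'-\partial h_b)\ge M-2\mu .
\end{equation}
So the cochain $\psi_1\cup\dots\cup\psi_d$ on $\Gamma$ has valuation at least $-2d\mu$, and its coboundary has valuation at least $M-2d\mu$. As $H^{d+1}(\Gamma,A^\circ)=0$, it differs from a cocycle $\psi$ by a cochain of valuation at least $M-2d\mu$.

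The group $H^d(\Gamma,A^\circ)$ is the module of coinvariants of $A^\circ$. So the class of $\psi$ is represented by some $f\in A$ with $v(f)\ge-2d\mu$. Let $t=p^{-md}\tr_{A/R'}$ be the normalised trace. In $H^d(\Gamma,A)$ the class of $\psi$ is $t(f)\,\gamma_1\cup\dots\cup\gamma_d$.

\emph{Step 2: the size of $t(f)$.} Pull back to $G_{E'}$ at a generic point. There $a_b'\circ\rho\equiv\kappa(u_b')\pmod{p^M}$. By \eqref{eq:psi}, the cocycle $\psi$ differs from the cup product of the cocycles $\kappa(u_b')+\partial h_b$ by a cocycle of valuation at least $M-2d\mu$. By (a),
\[
v_{E'}\bigl(t(f)\,\omega_T-\alpha'\bigr)\ge M-2d\mu .
\]
Hence $v_{E'}(t(f)\omega_T)=v_{E'}(\alpha')$. By Proposition~\ref{prop:Sen}(2), we also have $p^{(n+j)d}\,t(f)/\Delta\equiv1\pmod p$ at every generic point, and therefore in $\widetilde R$. So $t(f)$ vanishes nowhere, and it is a unit of $R'$.

\emph{Step 3: the root.} Put $s=t(fy)/t(f)\in R'$, and fix a generic point. The form $p^{-md}\omega_T=\bigwedge_i\dlog T_i^{1/p^m}$ is integral in every factor of $A\otimes_{R'}E'$. So (c) gives $v_{E'}(t(z)\omega_T)\ge v(z)$ for all $z\in A\otimes_{R'}E'$. By Step~2 and \eqref{eq:small},
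\[
v\bigl(t(fz)/t(f)\bigr)\ge v(z)-2d\mu-v_{E'}(\alpha')\ge v(z)-\tfrac{2}{3q}.
\]
The derivations $T_i\,\partial/\partial T_i$ are bounded on $R$, so $v_{E'}(dx)\ge n-c$ by Proposition~\ref{prop:Sen}(1). By Lemma~\ref{lem:Cartier} there is $y'\in\cO_{E'}$ with $y'^q\equiv x\pmod p$. Then $v(y-y')\ge1/q$ in $A\otimes_{R'}E'$. Taking $z=y-y'$, and using that $t$ is $E'$-linear, we find $v(s-y')\ge1/(3q)$. Thus $v(s^q-x)>0$ at each Shilov point of $R'$, as required.
\end{proof}

\section{The cohomology of congruence covers}\label{sec:covers}

\subsection{Towers over $p$-adic fields}

\begin{thm}\label{thm:padic}
Let $S$ be a smooth quasi-projective variety over $F$, and let $\mathbb L$ be a $\Z_p$-local system on $S$ with injective Higgs field. Let $X$ be a connected smooth projective variety of dimension $d$ over $\Qpbar$, with a semismall morphism to $S_{\Qpbar}$. There are $C,\epsilon>0$ such that
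\[
\dim H^i(Y,\Fl)\le C\deg(Y/X)\,p^{-\epsilon n|i-d|}
\]
for all $\ell\ne p$ and all connected finite \'etale covers $Y\to X$ on which $\mathbb L/p^n$ is constant.
\end{thm}

\begin{proof}
Put $X_n=X\times_SS_n$. Since $X$ is proper, $\varprojlim|X_n^\an|$ is quasi-compact. So for some $n_0$ the image of $X_{n_0}^\an$ is covered by finitely many good affinoids $V^\alpha\subset S_{n_0}^\an$. Fix a projective compactification of $S_{n_0}$. Refining the cover, we may assume that $V^\alpha=\{|g_l^\alpha|\le|g_0^\alpha|\text{ for all }l\}$, where $(g_l^\alpha)_l$ are forms over $\Qpbar$ of a common degree with no common zero on the compactification.

Consider all products $z\prod_\alpha g^\alpha_{l_\alpha}$, where $z$ is a projective coordinate and $l_\alpha=0$ for at least one $\alpha$. They define an immersion of a Zariski neighbourhood of the image of $X_{n_0}$, and so a semismall morphism $x:X_{n_0}\to\PP^N$. At a point of $X_{n_0}^\an$ where the product $x_i$ is largest, each of its factors is largest in its own system, because the $V^\alpha$ cover the image. These conditions on the factors cut out a rational subset of some $V^\alpha$. It is a good affinoid, on which all $x_l/x_i$ are bounded by $1$, and $U_i$ maps into it.

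If $\mathbb L/p^{2n}$ is constant on $Y$ and $2n\geq n_0$, then $Y$ maps to $S_{2n}$, and it covers one of the finitely many components of $X_{n_0}$. By Theorem~\ref{thm:roots}, for large $n$ the morphism $x$ is $q$-inseparable on $Y$ for every power $q\le p^{\epsilon n}$ of $p$. Theorem~\ref{C} now gives the bound, with a smaller $\epsilon$. The finitely many remaining $n$ are covered by Theorem~\ref{C} for $X$ with $q=1$.
\end{proof}

\subsection{Complex varieties}\label{subsec:complex}

\begin{proof}[Proof of Theorem~\ref{A}]
The data descend to a finitely generated field. Under an isomorphism $\mathbb C\cong\Qpbar$ they are therefore defined over some $F$. Take $\mathbb L=R^mf_*\Z_p/\mathrm{torsion}$. Passing to the graded piece of degree zero in the relative de Rham comparison theorem \cite[Thm.~8.8]{Sc1} identifies $(\mathcal H,\theta)$ with $\bigoplus_{a+b=m}R^bf_*\Omega^a_{\mathcal A/S}$ and the graded Gauss--Manin connection. This Higgs field is the differential of the period map, so it is injective.

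Theorem~\ref{thm:padic} and Artin's comparison theorem give the result for $\F=\Fl$. Betti numbers depend only on the characteristic of the field, and the rational ones are bounded by those over $\Fl$. So the general case follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Every field has characteristic different from $2$ or from $3$. So Theorem~\ref{A}, for $p=2$ and $p=3$, gives uniform convergence when $i\ne d$. The case $i=d$ follows from $\chi(Y_m)=\deg(Y_m/X)\chi(X)$. For every prime $\ell$, the $\ell$-rank of the torsion in $H^i(Y_m,\Z)$ is at most the dimension of each of $H^i(Y_m,\Fl)$ and $H^{i-1}(Y_m,\Fl)$. One of these degrees differs from $d$, and the last assertion follows from the uniformity in $\ell$.
\end{proof}

\begin{rem}\label{rem:Shimura}
Let $S$ be any Shimura variety of neat level, and let $\mathbb V$ be attached to the adjoint representation. By \cite[Thm.~1.2]{DLLZ}, the $p$-adic local system $\mathbb V\otimes\Z_p$ on the canonical model is de Rham, and corresponds to the usual automorphic filtered connection. Its Higgs field is therefore injective. So Theorems~\ref{A} and~\ref{B} hold for such $S$, whether or not $\mathbb V$ is known to come from a family of varieties.
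\end{rem}

\appendix
\section{General hyperplane sections}

\subsection{Restriction and weak Lefschetz}
We work over an algebraically closed field in which $\ell$ is invertible. Let $\cG$ be a perverse sheaf on a projective scheme $Z\subset\PP^M$. If $s:Z\to\PP^N$ is any morphism and $H$ is a general hyperplane, then $\cG|_{s^{-1}H}[-1]$ is perverse. Now let $i$ be the inclusion of a general hyperplane of $\PP^M$, and $j$ that of its complement. For any given constructible complex $K$ we have
\numequation\label{eq:purity}
i^!K\cong i^*K[-2],\qquad Rj_*j^*K\cong K\otimes Rj_*\Fl .
\end{equation}
These statements hold for the universal hyperplane, which is smooth over $Z$, and they descend to a general one by generic base change \cite[Th.\ finitude, 1.9]{De}. Betti numbers of fibres are constructible functions, so several general choices may be made in any order.

The following recursion is due to Katz \cite{Ka}; for perverse sheaves see also \cite{RS}.

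\begin{lem}\label{lem:Katz}
For $j\ge0$ we have $\dim H^{\pm j}(Z,\cG)\le b_j(\cG)\le\sum_{a\ge j}4^{a-j}|\chi_a(\cG)|$.
\end{lem}

\begin{proof}
Put $\cG'=i^*\cG[-1]$. Artin vanishing on the affine complement, together with \eqref{eq:purity}, shows that for $a>0$ the group $H^{-a}(\cG)$ injects into $H^{1-a}(\cG')$, and $H^a(\cG)$ is a quotient of $H^{a-1}(\cG')$. Iterating gives the first inequality. It also follows that $\sum_{a\ne0}\dim H^a(\cG)\le2b_1(\cG)$, so $b_0(\cG)\le|\chi_0(\cG)|+4b_1(\cG)$. Iterating this gives the second.
\end{proof}

\subsection{Concentration in one degree}
The next lemma is a form of Beilinson's basic lemma \cite[Lem.~3.3]{Be1}. For its use with torsion coefficients, see also \cite[App.~A]{EG}.

\begin{lem}\label{lem:basic}
Let $j_1,j_2$ be the inclusions of the complements of two general hyperplanes $H_1,H_2$. Then $\cG^\dagger=\cG\otimes j_{1!}\Fl\otimes Rj_{2*}\Fl$ is perverse, its cohomology is concentrated in degree $0$, and
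\[
\dim H^0(Z,\cG^\dagger)=\chi_0(\cG)-2\chi_1(\cG)+\chi_2(\cG).
\]
\end{lem}

\begin{proof}
By \eqref{eq:purity}, $\cG^\dagger=j_{1!}j_1^*Rj_{2*}j_2^*\cG=Rj_{2*}j_2^*j_{1!}j_1^*\cG$. This is perverse, as both immersions are affine. By the first expression, its cohomology is the compactly supported cohomology of a perverse sheaf on the affine scheme $Z\setminus H_1$, so it lies in degrees $\ge0$. By the second, it is the cohomology of a perverse sheaf on $Z\setminus H_2$, so it lies in degrees $\le0$. The dimension is then the Euler characteristic, which \eqref{eq:purity} computes.
\end{proof}

\end{document}
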